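\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{notation}{Notation}[section]
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{A linear bound for the number of moduli by the Miyaoka--Yau defect}
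\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $X$ be a complex projective manifold of dimension $n\ge 2$ and $D$ a
  simple normal crossing divisor, possibly zero, such that $L=K_X+D$ is ample.
  Denote by $\Delta=(2(n+1)c_2-nc_1^2)\cdot L^{n-2}$ the defect in the
  logarithmic Miyaoka--Yau inequality. We apply the Bogomolov inequality to a
  Higgs bundle built from all first order deformations of $(X,D)$. When
  $\Delta<L^n/(2n+2)$, this shows that the deformations are all carried by one
  divisor, whose degree satisfies an asymptotically sharp bound in terms of
  $\Delta$. We deduce, with no restriction on $\Delta$, that
  $h^1(X,T_X(-\log D))\le C_n\Delta$ for an explicit constant $C_n$ depending
  only on $n$. Thus the number of moduli of a canonically polarized manifold
  is bounded by its Miyaoka--Yau defect, independently of its volume. This is a
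  quantitative form, in every dimension, of the Calabi--Vesentini rigidity
  theorem for ball quotients.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $X$ be a complex projective manifold of dimension $n\ge2$ with ample
canonical bundle. By Yau \cite{yau}, and for surfaces also by Miyaoka
\cite{miyaoka-chern}, we have
$$\left(2(n+1)c_2(X)-nc_1(X)^2\right)\cdot K_X^{n-2}\ge 0\ ,$$
and Yau showed that equality characterizes quotients of the ball. For these
manifolds Calabi and Vesentini \cite{calabi-vesentini} had proved that
$H^1(X,T_X)=0$. So one relation between two Chern numbers forces $X$ to have
no moduli. The general problem of bounding the number of moduli by numerical
invariants goes back to Castelnuovo. For minimal surfaces of general type
Catanese \cite{catanese} proved the bound $10\chi(\cO_X)+3K_X^2+108$, and Guerra
and Pirola \cite{guerra-pirola} the bound $11\chi(\cO_X)+K_X^2$. Such bounds
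grow with the volume even on the Miyaoka--Yau line, while the theorems of Yau
and Calabi--Vesentini say nothing once the inequality is strict. Stover and
Urz\'ua \cite{stover-urzua} constructed rigid surfaces with Chern slope
approaching the extremal one. It is natural to ask how many moduli a manifold
can have when the Miyaoka--Yau inequality is close to an equality.

We answer this question by showing that the number of moduli is at most a
dimensional constant times the defect in the inequality. Our main concern is
dimension $n\ge3$, where we know of no earlier estimate of this kind. The
argument allows a boundary. Throughout the paper $X$ is a connected complex
projective manifold of dimension $n\ge2$ and $D$ is a reduced simple normal
crossing divisor, possibly zero, such that $L=K_X+D$ is ample. We write
$$\Omega=\Omega^1_X(\log D)\ ,\qquad \cT=T_X(-\log D)\ ,\qquad v=L^n\ .$$
The group $H^1(X,\cT)$ parametrizes the locally trivial first order
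deformations of $(X,D)$, see \cite{kawamata}. The statements use the following
two notions.

\begin{definition}
  The \emph{Miyaoka--Yau defect} of $(X,D)$ is the integer
  $$\Delta=\left(2(n+1)c_2(\Omega)-nL^2\right)\cdot L^{n-2}\ .$$
  It is non negative, see \cite{guenancia-taji} or Proposition
  \ref{proposition:variance} below.
\end{definition}

\begin{definition}
  An effective divisor $Z$ \emph{carries the deformations} of $(X,D)$ if the
  natural map $H^1(X,\cT)\to H^1(X,\cT(Z))$ is zero. Equivalently, every class
  in $H^1(X,\cT)$ is the coboundary of a section of $\cT(Z)/\cT$. The
  \emph{degree} of $Z$ is $Z\cdot L^{n-1}$.
\end{definition}

\begin{theorem}[Miyaoka--Yau inequality with a divisorial term]
  \label{theorem:main}
  Suppose that $\Delta<v/(2n+2)$. Then the deformations of $(X,D)$ are carried
  by an effective divisor $Z$ whose degree $\delta$ satisfies
  $\delta\le\Delta$ and
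  \begin{equation}\label{equation:main}
    \Delta\ \ge\ 2\delta\left(1-\frac{(n+1)\delta}{v}\right)\ .
  \end{equation}
\end{theorem}

\begin{remark}
  Every sufficiently ample divisor carries the deformations, so the content of
  the theorem is the bound on the degree. The zero divisor carries them if and
  only if $H^1(X,\cT)=0$. For $D=0$ and $\Delta=0$ we therefore recover the
  infinitesimal rigidity of compact ball quotients.
\end{remark}

The proof also controls the second Chern character of a sheaf of polar parts
along $Z$. Counting the sections of this sheaf gives our main result.

\begin{theorem}\label{theorem:bound}
  Set $m=\frac12(n+2)(n^2+n+4)+1$.
  \begin{enumerate}[label=(\roman*)]
    \item For every pair $(X,D)$ as above,
      \begin{equation}\label{equation:bound}
        h^1(X,\cT)\ \le\ C_n\,\Delta\ ,\qquad C_n=4n^2(2n+3)^nm^n\ .
      \end{equation}
    \item If $\Delta<v/(2n+2)$, then $C_n$ can be replaced by
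      $n(2n+3)^{n-2}m^{n-1}$.
  \end{enumerate}
\end{theorem}

The proof draws on several known ideas. Simpson \cite{simpson} obtained the
Miyaoka--Yau inequality from the Bogomolov inequality for the Higgs bundle
$T_X\oplus\cO_X$. Applying the Bogomolov inequality to the extension defined by
a cohomology class is the method of Mumford's proof of Ramanujam's vanishing
theorem and of Reider \cite{reider}. Related vanishing theorems in higher rank
are due to Sun \cite{sun} and, for Higgs bundles with vanishing Chern classes,
to Arapura \cite{arapura}. Combining a Harder--Narasimhan filtration with the
Hodge index theorem follows Miyaoka \cite{miyaoka-minimal}, and our count of
sections is modelled on the Le Potier--Simpson estimate
\cite[\S3.3]{huybrechts-lehn}. Here we extend by the whole of $H^1(X,\cT)$ at
once. When the defect is small, the resulting bundle has a subsheaf of rank
exactly $h^1(X,\cT)$ and of degree close to zero, and the extension splits over
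this subsheaf.

The dimension of the Kuranishi space is at most $h^1(X,\cT)$, so Theorem
\ref{theorem:bound} immediately gives:

\begin{corollary}[Number of moduli]\label{corollary:moduli}
  The moduli space of canonically polarized manifolds has dimension at most
  $C_n\Delta$ at every point corresponding to a manifold of dimension $n\ge2$
  and defect $\Delta$. In particular, if $X_i$ is a sequence of such manifolds
  of dimension $n$ with
  $c_2(X_i)\cdot K_{X_i}^{n-2}/K_{X_i}^n\to n/(2n+2)$, then the number of
  moduli of $X_i$ is $o(K_{X_i}^n)$.
\end{corollary}

In the absence of divisors of small degree, Theorem \ref{theorem:main} gives
rigidity in an explicit range of Chern ratios.

\begin{corollary}[Rigidity criterion]\label{corollary:rigidity}
  Let $k\ge 2n+2$ be a real number such that every prime divisor on $X$ has
  degree at least $v/k$. If
  $$\Delta<\frac{2v}{k}\left(1-\frac{n+1}{k}\right)\ ,$$
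  then $H^1(X,\cT)=0$. In particular $H^1(X,\cT)=0$ if $\Delta<v/(2n+2)$, the
  Picard number of $X$ is one, and $L$ is at most $2n+2$ times the ample
  generator of the N\'eron--Severi group modulo torsion.
\end{corollary}

\begin{remark}
  The exponent of $\Delta$ in \eqref{equation:bound} cannot be lowered. For a
  smooth hypersurface of degree $d$ in $\mathbb{P}^{n+1}$ we have
  $h^1(T_X)\sim d^{n+1}/(n+1)!$ and $\Delta\sim(n+2)d^{n+1}$ as $d\to\infty$.
  We have made no attempt to optimize $C_n$, and for surfaces far from the
  Miyaoka--Yau line the bounds of \cite{catanese,guerra-pirola} are better.
  Calabi and Vesentini also proved that $H^q(X,T_X)=0$ for $1<q<n$ on a ball
  quotient. We do not know whether these groups satisfy a bound like
  \eqref{equation:bound}.
\end{remark}

Our last result shows that, in every dimension, the coefficient $2$ in
\eqref{equation:main} is optimal and that a small value of $\Delta/v$ does not
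by itself imply rigidity.

\begin{proposition}\label{proposition:example}
  For every $n\ge2$ and $\epsilon>0$ there is a canonically polarized manifold
  $X$ of dimension $n$ such that, with $D=0$, we have $0<\Delta<\epsilon v$ and
  every effective divisor carrying the deformations of $X$ has degree at least
  $\Delta/(2+\epsilon)$. In particular $H^1(X,T_X)\ne0$.
\end{proposition}

The examples are double covers of ball quotients. They are constructed at the
end of \S\ref{section:final}.

\section{Preliminaries}

We first state the two results on semistability that we use. We then fix a
projective embedding of $X$ by a multiple of $L$ depending only on $n$, and
prove two vanishing statements on its linear sections.

\subsection{Bogomolov inequality for logarithmic Higgs sheaves}

For a coherent sheaf $\cM$ on $X$ we put $\deg\cM=c_1(\cM)\cdot L^{n-1}$. If its
rank is positive, its slope is $\mu(\cM)=\deg\cM/\rk\cM$. A \emph{Higgs sheaf} is
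a coherent sheaf $\cM$ with an $\cO_X$-linear map
$\theta\colon\cM\to\cM\otimes\Omega$ such that $\theta\wedge\theta=0$. A torsion
free Higgs sheaf is \emph{semistable} if no nonzero $\theta$-invariant subsheaf
has larger slope. Every torsion free Higgs sheaf has a Harder--Narasimhan
filtration by $\theta$-invariant subsheaves, whose successive quotients are
torsion free semistable Higgs sheaves of strictly decreasing slopes.

\begin{theorem}\label{theorem:known}
  With the notation above:
  \begin{enumerate}[label=(\roman*)]
    \item Every nonzero subsheaf of $\cT$ has slope at most $-v/n$.
    \item Every torsion free semistable Higgs sheaf $\cM$ of rank $r$ satisfies
      $$\left(2rc_2(\cM)-(r-1)c_1(\cM)^2\right)\cdot L^{n-2}\ge0\ .$$
  \end{enumerate}
\end{theorem}

\begin{proof}
  Part (i) is the semistability of $\cT$, see \cite[Theorem A]{guenancia}.
  Part (ii) is due to Simpson \cite{simpson} for $D=0$. For the logarithmic
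  case see Mochizuki \cite[Chapter 6]{mochizuki}, with trivial parabolic
  structure, and Langer \cite{langer}.
\end{proof}

\begin{corollary}\label{corollary:bogomolov}
  A torsion free semistable Higgs sheaf $\cM$ of rank $r$ satisfies
  $$\ch_2(\cM)\cdot L^{n-2}\ \le\ \frac{r\,\mu(\cM)^2}{2v}\ .$$
\end{corollary}

\begin{proof}
  We have $2rc_2-(r-1)c_1^2=c_1^2-2r\ch_2$, and the Hodge index theorem gives
  $c_1(\cM)^2\cdot L^{n-2}\le(\deg\cM)^2/v$.
\end{proof}

\subsection{An effective embedding}

Let $Y$ be a projective manifold, $D'$ a reduced simple normal crossing divisor
and $A$ an ample divisor on $Y$. Then
\begin{equation}\label{equation:logkodaira}
  H^i(Y,K_Y+D'+A)=0\qquad\text{for } i>0\ .
\end{equation}
This is Kawamata--Viehweg vanishing for the boundary $(1-t)D'$ and the ample
$\mathbb{Q}$-divisor $A+tD'$, where $t>0$ is small and rational.

\begin{notation}
  We set $H=mL$, with $m$ as in Theorem \ref{theorem:bound}.
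\end{notation}

\begin{lemma}\label{lemma:embedding}
  The divisor $H$ is very ample and $H-D$ is nef.
\end{lemma}

\begin{proof}
  Put $c=n(n+1)/2$ and $B=(c+2)L$, so that $H=L+(n+2)B$. We use Koll\'ar's form
  \cite[Theorem 5.8]{kollar} of the theorem of Angehrn and Siu
  \cite{angehrn-siu}. It says that, on a projective klt pair $(X,\Gamma)$ of
  dimension $n$, a Cartier divisor numerically equivalent to $K_X+\Gamma+N$ is
  base point free whenever $N$ is an ample $\mathbb{Q}$-divisor with
  $N^{\dim W}\cdot W>c^{\dim W}$ for every subvariety $W$ of positive
  dimension. For small rational $t>0$ take $\Gamma=(1-t)D$ and
  $N=cL+(L+tD)$. The hypothesis holds because $L$ is an ample Cartier divisor
  and $L+tD$ is ample. Hence $B$ is base point free.

  By \eqref{equation:logkodaira}, both $K_X+(n+1)B$ and $K_X+D+(n+1)B$ are
  $0$-regular with respect to $B$. A $0$-regular line bundle is globally
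  generated, and its tensor product with $\cO_X(B)$ is very ample
  \cite[Theorem 1.8.5 and Example 1.8.22]{lazarsfeld}. Thus
  $H=K_X+D+(n+2)B$ is very ample and $H-D=K_X+(n+2)B$ is nef.
\end{proof}

\begin{lemma}\label{lemma:nef}
  The vector bundle $\cW=\Omega(2H)$ is nef.
\end{lemma}

\begin{proof}
  Let $C\subset X$ be an irreducible curve, contained in exactly $s$ components
  of $D$. Let $Y$ be the connected component of their intersection that contains
  $C$, with $Y=X$ if $s=0$. Let $D'$ be the divisor cut on $Y$ by the remaining
  components of $D$. Taking residues gives an exact sequence of vector bundles
  $$0\to\Omega^1_Y(\log D')\to\Omega|_Y\to\cO_Y^{\oplus s}\to0\ .$$
  The bundle $\Omega_Y^1(2H)$ is a quotient of the restriction of
  $\Omega^1_{\mathbb{P}}(2)$, where $\mathbb{P}$ is the ambient projective
  space, so it is globally generated. It maps to $\Omega^1_Y(\log D')(2H)$
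  isomorphically at the generic point of $C$. The pullback of the latter bundle
  to the normalization of $C$ is therefore generically generated by global
  sections, hence nef. Since an extension of nef bundles is nef, so is the
  pullback of $\cW$.
\end{proof}

\subsection{Vanishing on linear sections}

By a \emph{linear section} we mean $X$ itself or a smooth complete intersection
of members of $|H|$, of positive dimension.

\begin{lemma}\label{lemma:vanishing}
  Let $Y$ be a linear section.
  \begin{enumerate}[label=(\roman*)]
    \item If $N$ is a divisor on $X$ with $(N+2H)\cdot H^{n-1}<0$, then
      $H^0(Y,\cT(N)|_Y)=0$.
    \item If $\dim Y\ge2$ and $j\ge2n+3$, then $H^1(Y,\cT(-jH)|_Y)=0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A nonzero section in (i) stays nonzero on a general one dimensional linear
  section $C\subset Y$. It defines a nonzero map $\cW|_C\to\cO_C(N+2H)$ from a nef
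  bundle to a line bundle of negative degree, which is impossible.

  The group in (ii) is dual to $H^{\dim Y-1}(Y,K_Y\otimes\Omega(jH)|_Y)$. Since
  $\det\cW=\cO_X(L+2nH)$, we have
  $$\Omega(jH)=\cW\otimes\det\cW\otimes\cO_X(A)\ ,\qquad A=(j-2n-2)H-L\ ,$$
  and $A$ is ample. The Griffiths vanishing theorem
  \cite[Theorem 7.3.1 and Variant 7.3.2]{lazarsfeld} states that
  $K_Y\otimes\cW\otimes\det\cW\otimes\cO_Y(A)$ has no higher cohomology when $\cW$
  is nef and $A$ is ample on $Y$. This proves (ii).
\end{proof}

\section{Main construction}\label{section:construction}

In this section we enlarge Simpson's Higgs bundle by the universal extension of
$\cT$. This changes the rank but not the Chern classes. The Bogomolov inequality
then forces the Harder--Narasimhan slopes of the new bundle to cluster near two
values.

\begin{notation}
  We put $V=H^1(X,\cT)$ and $w=v/(n+1)$.
\end{notation}

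\subsection{Definition of \texorpdfstring{$\cF$}{F}}

The identity of $V$, viewed in
$\mathrm{Ext}^1(V\otimes\cO_X,\cT)=V^*\otimes V$, defines an extension
\begin{equation}\label{equation:universal}
  0\to\cT\to\cU\to V\otimes\cO_X\to0
\end{equation}
whose coboundary map $V\to H^1(X,\cT)$ is an isomorphism. Set
$$\cE=\cT\oplus\cO_X\ \subset\ \cF=\cU\oplus\cO_X\ .$$
Define $\theta\colon\cF\to\cF\otimes\Omega$ to be zero on $\cU$ and to send the
section $1$ of $\cO_X$ to the identity in
$\cT\otimes\Omega\subset\cU\otimes\Omega$. Then $\theta\wedge\theta=0$ and
\begin{equation}\label{equation:theta}
  \ker\theta=\cU\ ,\qquad\theta(\cF)\subset\cE\otimes\Omega\ .
\end{equation}
In particular $\cE$ is $\theta$-invariant, and $\cF/\cE=V\otimes\cO_X$.

\begin{lemma}\label{lemma:slopes}
  The Higgs bundle $\cE$ is semistable of slope $-w$. Moreover:
  \begin{enumerate}[label=(\roman*)]
    \item Every $\theta$-invariant subsheaf $\cM\subset\cF$ satisfies
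      $\deg\cM\le-w\rk(\cM\cap\cE)$.
    \item Every nonzero torsion free Higgs quotient of $\cF$ has slope at least
      $-w$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The bundle $\cE$ has rank $n+1$ and degree $-v$. Consider a nonzero
  $\theta$-invariant subsheaf of $\cE$. If it lies in $\cT$, its slope is at most
  $-v/n<-w$ by Theorem \ref{theorem:known}. Otherwise it projects nontrivially to
  $\cO_X$, so by invariance it contains $\cT$ at the generic point. It then has
  rank $n+1$ and degree at most $\deg\cE$. Hence $\cE$ is semistable.

  In (i), semistability gives $\deg(\cM\cap\cE)\le-w\rk(\cM\cap\cE)$. The quotient
  $\cM/(\cM\cap\cE)$ is a subsheaf of a trivial bundle, so its degree is at most
  zero.

  In (ii), let $\cM$ be the quotient and $\cM'$ the image of $\cE$ in it.
  Semistability gives $\deg\cM'\ge-w\rk\cM'\ge-w\rk\cM$. The sheaf $\cM/\cM'$ is a
  quotient of a trivial bundle, so its degree is at least zero.
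\end{proof}

\subsection{Chern classes and slopes of \texorpdfstring{$\cF$}{F}}

The bundles $\cF$, $\cE$ and $\cT$ have the same Chern classes. From
$\ch_2=\frac12c_1^2-c_2$ and the definition of $\Delta$ we get
\begin{equation}\label{equation:chern}
  \deg\cF=-v\ ,\qquad
  \ch_2(\cF)\cdot L^{n-2}=\ch_2(\cT)\cdot L^{n-2}=\frac{v-\Delta}{2n+2}\ .
\end{equation}

\begin{notation}\label{notation:hn}
  Let $0=\cF_0\subset\cF_1\subset\dots\subset\cF_l=\cF$ be the Harder--Narasimhan
  filtration of the Higgs bundle $\cF$. We denote the rank of $\cF_i/\cF_{i-1}$ by
  $r_i$ and its slope by $-x_iw$.
\end{notation}

Lemma \ref{lemma:slopes} and \eqref{equation:chern} give
\begin{equation}\label{equation:xi}
  0\le x_1<\dots<x_l\le1\ ,\qquad\sum_{i=1}^l r_ix_i=n+1\ ,
\end{equation}
and Corollary \ref{corollary:bogomolov} reads
\begin{equation}\label{equation:pieces}
  \ch_2(\cF_i/\cF_{i-1})\cdot L^{n-2}\ \le\ \frac{w\,r_ix_i^2}{2n+2}\ .
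\end{equation}

\begin{proposition}\label{proposition:variance}
  We have
  $$0\ \le\ w\sum_{i=1}^l r_ix_i(1-x_i)\ \le\ \Delta\ .$$
\end{proposition}

\begin{proof}
  The first inequality follows from \eqref{equation:xi}. Summing
  \eqref{equation:pieces} over $i$ and using \eqref{equation:chern}, we find
  $v-\Delta\le w\sum r_ix_i^2$. Since $v=w\sum r_ix_i$, this is the second
  inequality.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}

In this section we assume that $\Delta<v/(2n+2)=w/2$. We cut the filtration of
Notation \ref{notation:hn} at the slope $-w/2$. Let $p\ge0$ be the number of
indices $i$ with $x_i<1/2$, and set
$$\cG=\cF_p\ ,\qquad y=\sum_{i\le p}r_ix_i\ ,\qquad
y'=\sum_{i>p}r_i(1-x_i)\ .$$
Note that $\deg\cG=-wy$. The first step is to determine the rank of $\cF/\cG$,
using that it is an integer.

\begin{lemma}\label{lemma:rank}
  The sheaf $\cF/\cG$ has rank $n+1$. Moreover
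  $$wy\le\Delta\qquad\text{and}\qquad 2wy(1-y)\le\Delta\ .$$
\end{lemma}

\begin{proof}
  We have $1-x_i\ge1/2$ for $i\le p$ and $x_i\ge1/2$ for $i>p$. Proposition
  \ref{proposition:variance} therefore gives
  $$y+y'\le\frac{2\Delta}{w}<1\ .$$
  By \eqref{equation:xi},
  $$\rk(\cF/\cG)=\sum_{i>p}r_i=y'+\sum_{i>p}r_ix_i=n+1+y'-y\ .$$
  Thus $y'-y$ is an integer. Since $y,y'\ge0$ and $y+y'<1$, we conclude that
  $y=y'$. This gives the rank and the inequality $wy\le\Delta$.

  By the definition of $y$ and $y'$ we have $x_i\le y$ for $i\le p$, and
  $1-x_i\le y'=y$ for $i>p$. Hence
  $$\sum_{i=1}^l r_ix_i(1-x_i)\ \ge\ (1-y)\sum_{i\le p}r_ix_i
  +(1-y)\sum_{i>p}r_i(1-x_i)=2y(1-y)\ ,$$
  and Proposition \ref{proposition:variance} gives the last inequality.
\end{proof}

\begin{lemma}\label{lemma:transverse}
  We have $\cG\cap\cE=0$ and $\cG\subset\cU$.
\end{lemma}

\begin{proof}
  Lemma \ref{lemma:slopes}(i) gives $\rk(\cG\cap\cE)\le y<1$. So the torsion free
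  sheaf $\cG\cap\cE$ is zero. Since $\cG$ is $\theta$-invariant and $\Omega$ is
  locally free, \eqref{equation:theta} gives
  $$\theta(\cG)\subset(\cG\otimes\Omega)\cap(\cE\otimes\Omega)
  =(\cG\cap\cE)\otimes\Omega=0\ .$$
  Hence $\cG\subset\ker\theta=\cU$.
\end{proof}

Dividing $\cU$ by $\cG$ now produces a modification of $\cT$ along a divisor. We
record its properties in the form needed in \S\ref{section:final}.

\begin{proposition}\label{proposition:modification}
  There are an effective divisor $Z$ and a coherent sheaf $\cT'$ with
  $\cT\subset\cT'\subset\cT(Z)$, such that $\cQ=\cT'/\cT$ and
  $\delta=Z\cdot L^{n-1}$ satisfy the following.
  \begin{enumerate}[label=(\roman*)]
    \item The sheaf $\cQ$ is a quotient of $V\otimes\cO_Z$, and $c_1(\cQ)=Z$.
    \item The coboundary map $H^0(X,\cQ)\to H^1(X,\cT)$ is surjective.
    \item We have $\delta\le\Delta$ and $2\delta(1-\delta/w)\le\Delta$.
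    \item We have $\ch_2(\cQ)\cdot L^{n-2}\le(\Delta-\delta)/(2n+2)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Put $\cT'=\cU/\cG$. Then $\cF/\cG=\cT'\oplus\cO_X$, so $\cT'$ is torsion free,
  and it has rank $n$ by Lemma \ref{lemma:rank}. By Lemma
  \ref{lemma:transverse} the map $\cT\to\cT'$ is injective. We may thus regard
  $\cT'$ as a sheaf of rational sections of $\cT$.

  Let $Z$ be the divisor of zeros of $\det\cT\to\det\cT'$. Then $c_1(\cQ)=Z$.
  Outside a closed set of codimension at least two the sheaf $\cT'$ is locally
  free, and the inclusion $\cT\subset\cT'$ is given locally by a matrix whose
  determinant is an equation of $Z$. By Cramer's rule $\cT'\subset\cT(Z)$ there.
  Since $\cT(Z)$ is locally free, this inclusion holds on all of $X$. In
  particular $\cQ$ is an $\cO_Z$-module.

  The projection $\cU\to\cT'$ induces a morphism from
  \eqref{equation:universal} to the sequence
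  \begin{equation}\label{equation:modification}
    0\to\cT\to\cT'\to\cQ\to0\ ,
  \end{equation}
  which is the identity on $\cT$ and a surjection $V\otimes\cO_X\to\cQ$ on the
  right. This proves (i). It also shows that the isomorphism
  $V\to H^1(X,\cT)$ factors through $H^0(X,\cQ)$, which proves (ii).

  We have $\delta=\deg\cT'-\deg\cT=-\deg\cG=wy$, so (iii) follows from Lemma
  \ref{lemma:rank}. Finally, \eqref{equation:pieces} and $x_i^2\le x_i$ give
  $$\ch_2(\cT')\cdot L^{n-2}=\ch_2(\cF/\cG)\cdot L^{n-2}
  \le\frac{w}{2n+2}\sum_{i>p}r_ix_i=\frac{v-\delta}{2n+2}\ .$$
  Subtracting \eqref{equation:chern} we obtain (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
  By Proposition \ref{proposition:modification}(ii) the map
  $H^1(X,\cT)\to H^1(X,\cT')$ is zero. Since $\cT'\subset\cT(Z)$, the divisor $Z$
  carries the deformations of $(X,D)$. The two inequalities are those of part
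  (iii) of the same proposition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:rigidity}]
  The function $\varphi(t)=2t(1-t/w)$ is increasing on $[0,w/2]$, and
  $\varphi(w/2)=w/2$. By hypothesis $v/k\le w/2$ and
  $\Delta<\varphi(v/k)\le w/2$, so Theorem \ref{theorem:main} applies. It gives
  $\delta<w/2$ and $\varphi(\delta)\le\Delta<\varphi(v/k)$, whence
  $\delta<v/k$. Therefore $Z=0$ and $H^1(X,\cT)=0$. In the last assertion of
  the corollary, every prime divisor is numerically a positive multiple of the
  ample generator, so we can take $k=2n+2$.
\end{proof}

\section{Proof of Theorem \ref{theorem:bound} and Proposition
\ref{proposition:example}}\label{section:final}

We treat large and small defect separately. In the first case a bound that is
linear in the volume is enough. In the second we estimate $h^0(X,\cQ)$. Both
estimates are obtained by cutting with hyperplanes, and Lemma
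\ref{lemma:vanishing} ensures that only $2n+3$ twists contribute at each step.

\begin{notation}\label{notation:flag}
  We denote by $X=Y_n\supset Y_{n-1}\supset\dots\supset Y_1$ a flag of linear
  sections, where $Y_{k-1}$ is cut on $Y_k$ by a general member of $|H|$. Each
  $Y_k$ is smooth and connected of dimension $k$, and $D|_{Y_k}$ is a reduced
  simple normal crossing divisor. Since $K_X=L-D$, we have
  $K_X\cdot H^{n-1}\le L\cdot H^{n-1}$.
\end{notation}

\begin{proposition}\label{proposition:volume}
  For every pair $(X,D)$ with $L$ ample,
  $$h^1(X,\cT)\le4n^2(2n+3)^{n-1}m^n\,v\ .$$
\end{proposition}

\begin{proof}
  Put $a_k(j)=h^1(Y_k,\cT(-jH)|_{Y_k})$, and let $a_k$ be the maximum of
  $a_k(j)$ over $0\le j\le2n+2$. For $k\ge2$ the restriction sequence gives
  $$a_k(j)\le a_k(j+1)+a_{k-1}(j)\ ,$$
  and $a_k(2n+3)=0$ by Lemma \ref{lemma:vanishing}(ii). Hence
  $a_k\le(2n+3)a_{k-1}$, and so $h^1(X,\cT)\le(2n+3)^{n-1}a_1$.

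  On the curve $Y_1$ the function $a_1(j)$ is non decreasing, so
  $a_1=a_1(2n+2)$. By Lemma \ref{lemma:vanishing}(i) the bundle
  $\cT(-(2n+2)H)|_{Y_1}$ has no nonzero sections. By adjunction
  $\deg K_{Y_1}\le nH^n$. Riemann--Roch now gives
  \begin{align*}
    a_1&=L\cdot H^{n-1}+n(2n+2)H^n+\frac n2\deg K_{Y_1}\\
    &\le\left(1+2n+\frac52n^2\right)H^n\le4n^2m^nv\ .\qedhere
  \end{align*}
\end{proof}

\begin{proposition}\label{proposition:sections}
  Suppose that $\Delta<v/(2n+2)$, and let $\cQ$ be as in Proposition
  \ref{proposition:modification}. Then
  $$h^0(X,\cQ)\le n(2n+3)^{n-2}m^{n-1}\Delta\ .$$
\end{proposition}

\begin{proof}
  If $Z=0$ then $\cQ=0$, so assume $Z\ne0$. Write $\cQ_k=\cQ|_{Y_k}$ and
  $\cT'_k=\cT'|_{Y_k}$. As the flag is general, no $Y_k$ is contained in $Z$, and
  $Y_{k-1}$ contains no associated point of $\cQ_k$ or of
  $(\cT(Z)/\cT')|_{Y_k}$. A local equation of $Y_{k-1}$ is then a nonzerodivisor
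  on these two sheaves. By descending induction on $k$, for $2\le k\le n$ we
  obtain an inclusion $\cT'_k\subset\cT(Z)|_{Y_k}$, the equality
  $\ch(\cQ_k)=\ch(\cQ)|_{Y_k}$, and exact sequences
  \begin{gather}
    0\to\cT|_{Y_k}\to\cT'_k\to\cQ_k\to0\ ,\label{equation:restricted}\\
    0\to\cQ_k(-H)\to\cQ_k\to\cQ_{k-1}\to0\ .\label{equation:slice}
  \end{gather}
  In particular $h^0(\cQ_k(jH))$ is a non decreasing function of $j$ for
  $k\ge2$. Note also that $\delta\le\Delta<v$, so
  \begin{equation}\label{equation:small}
    Z\cdot H^{n-1}<L\cdot H^{n-1}\le\tfrac12H^n\ .
  \end{equation}

  \emph{Reduction to a surface.} Let $k\ge3$ and $j\ge2n+3$. By
  \eqref{equation:small} and Lemma \ref{lemma:vanishing}(i), the bundle
  $\cT(Z-jH)|_{Y_k}$ has no nonzero sections. The same holds for its subsheaf
  $\cT'_k(-jH)$. Lemma \ref{lemma:vanishing}(ii) and
  \eqref{equation:restricted} then give $H^0(\cQ_k(-jH))=0$. From
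  \eqref{equation:slice} we deduce
  $$h^0(\cQ_k)\le\sum_{j=0}^{2n+2}h^0(\cQ_{k-1}(-jH))
  \le(2n+3)\,h^0(\cQ_{k-1})\ .$$
  Therefore
  \begin{equation}\label{equation:reduction}
    h^0(X,\cQ)\le(2n+3)^{n-2}\,h^0(\cQ_2)\ .
  \end{equation}

  \emph{Vanishing on the surface.} Put $S=Y_2$, $\Gamma=Z|_S$ and
  $A=(n-1)H|_S$. By adjunction
  \begin{equation}\label{equation:adjunction}
    K_S=\left(L-D+(n-2)H\right)|_S\ ,\qquad A=K_S+D|_S+(H-L)|_S\ .
  \end{equation}
  Thus $H^1(S,A)=0$ by \eqref{equation:logkodaira}. The group
  $H^2(S,A-\Gamma)$ is dual to $H^0(S,K_S+\Gamma-A)$. This vanishes because, by
  \eqref{equation:small},
  $$(K_S+\Gamma-A)\cdot H|_S=(L-D+Z-H)\cdot H^{n-1}<0\ .$$
  It follows that $H^1(\cO_\Gamma(A))=0$. By Proposition
  \ref{proposition:modification}(i) there is a surjection
  $V\otimes\cO_\Gamma\to\cQ_2$, and its kernel has support of dimension at most
  one. Hence $H^1(\cQ_2(A))=0$.

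  \emph{Riemann--Roch.} The sheaf $\cQ_2$ has rank zero and first Chern class
  $\Gamma$. By the previous step,
  $$h^0(\cQ_2)\le h^0(\cQ_2(A))=\chi(\cQ_2(A))
  =\ch_2(\cQ)\cdot H^{n-2}+\Gamma\cdot\left(A-\tfrac12K_S\right)\ .$$
  By \eqref{equation:adjunction} we have
  $A-\frac12K_S=\frac12(nH+D-L)|_S$. Since $\Gamma$ is effective and both $H-D$
  and $L$ are nef,
  $$\Gamma\cdot\left(A-\tfrac12K_S\right)\le\frac{n+1}{2}\,Z\cdot H^{n-1}
  =\frac{n+1}{2}\,m^{n-1}\delta\ .$$
  Parts (iii) and (iv) of Proposition \ref{proposition:modification} now give
  $$h^0(\cQ_2)\le\left(\frac{m^{n-2}}{2n+2}+\frac{n+1}{2}\,m^{n-1}\right)\Delta
  \le n\,m^{n-1}\Delta\ .$$
  Together with \eqref{equation:reduction}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:bound}]
  Suppose first that $\Delta<v/(2n+2)$. Proposition
  \ref{proposition:modification}(ii) gives $h^1(X,\cT)\le h^0(X,\cQ)$, so
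  Proposition \ref{proposition:sections} proves (ii). The constant in (ii) is
  smaller than $C_n$, so (i) holds in this case too. Otherwise
  $v\le(2n+2)\Delta$, and (i) follows from Proposition
  \ref{proposition:volume}.
\end{proof}

It remains to construct the examples.

\begin{proof}[Proof of Proposition \ref{proposition:example}]
  By a theorem of Kazhdan \cite{kazhdan}, see also
  \cite[Chapter VIII]{borel-wallach}, there is a smooth compact ball quotient
  $Y_0$ of dimension $n$ with positive first Betti number. Let
  $a\colon Y_0\to J$ be its Albanese map and $\Theta$ a very ample divisor on
  $J$. Choose $c>0$ such that $cK_{Y_0}-a^*\Theta$ is nef.

  For an integer $k\ge1$, pull back multiplication by $k$ on $J$ along $a$, and
  let $Y$ be a connected component of the fibre product. We obtain a finite
  \'etale map $\pi\colon Y\to Y_0$ and a nonconstant map $b\colon Y\to J$ with
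  $[k]\circ b=a\circ\pi$. The divisor $M=b^*\Theta$ is base point free and not
  numerically trivial, and $k^2M\equiv\pi^*a^*\Theta$. Hence $tK_Y-M$ is nef for
  $t=c/k^2$. We take $k$ so large that $2t<1/n$.

  Let $f\colon X\to Y$ be the double cover defined by $M$ and branched along a
  smooth member of $|2M|$. Its ramification divisor $R$ is smooth, nonzero and
  linearly equivalent to $f^*M$. The divisor $K_X=f^*K_Y+R$ is ample, and both
  $R$ and $tK_X-R$ are nef. The exact sequence
  \begin{equation}\label{equation:cover}
    0\to f^*\Omega^1_Y\to\Omega^1_X\to\cO_R(-R)\to0
  \end{equation}
  gives $c_2(X)=f^*c_2(Y)+f^*K_Y\cdot R+2R^2$. As $Y$ is a ball quotient, we
  have $2(n+1)c_2(Y)=nK_Y^2$ in $H^4(Y,\mathbb{R})$. Therefore
  $$2(n+1)c_2(X)-nK_X^2=2K_X\cdot R+(3n+2)R^2\ .$$
  Put $\rho=R\cdot K_X^{n-1}$. Then $0<\rho\le tv$ and
  $0\le R^2\cdot K_X^{n-2}\le t\rho$, so that
  \begin{equation}\label{equation:example}
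    2\rho\ \le\ \Delta\ \le\ \left(2+(3n+2)t\right)\rho\ .
  \end{equation}

  We claim that every effective divisor $Z$ carrying the deformations of $X$ has
  degree at least $\rho$. Dualizing \eqref{equation:cover} gives inclusions
  $T_X\subset f^*T_Y\subset T_X(R)$ with $f^*T_Y/T_X=\cO_R(2R)$. This line bundle
  on $R$ is globally generated, so there is a section $s$ of $T_X(R)/T_X$ whose
  support is all of $R$. Since $Z$ carries the deformations, some section $s'$
  of $T_X(Z)/T_X$ has the same coboundary as $s$ in $H^1(X,T_X)$. Viewed as a
  section of $T_X(R+Z)/T_X$, the difference $s-s'$ then lifts to a global
  section of $T_X(R+Z)$.

  Suppose that $Z$ has degree less than $\rho$. Then $R+Z$ has degree less than
  $2tv<v/n$, and Theorem \ref{theorem:known}(i) gives $H^0(X,T_X(R+Z))=0$. Thus
  $s=s'$, so the reduced divisor $R$ is contained in the support of $Z$. This
  forces the degree of $Z$ to be at least $\rho$, a contradiction. The claim
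  follows.

  Since $t\to0$ as $k\to\infty$, the claim, the inequality $0<\rho\le tv$ and
  \eqref{equation:example} prove the proposition for $k$ large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{angehrn-siu} U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and
  point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995),
  291--308.

\bibitem{arapura} D.~Arapura, \emph{Kodaira--Saito vanishing via Higgs bundles
  in positive characteristic}, J. Reine Angew. Math. \textbf{755} (2019),
  293--312.

\bibitem{borel-wallach} A.~Borel and N.~Wallach, \emph{Continuous cohomology,
  discrete subgroups, and representations of reductive groups}, second edition,
  Amer. Math. Soc., 2000.

\bibitem{calabi-vesentini} E.~Calabi and E.~Vesentini, \emph{On compact, locally
  symmetric K\"ahler manifolds}, Ann. of Math. \textbf{71} (1960), 472--507.

\bibitem{catanese} F.~Catanese, \emph{On the moduli spaces of surfaces of general
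  type}, J. Differential Geom. \textbf{19} (1984), 483--515.

\bibitem{guenancia} H.~Guenancia, \emph{Semistability of the tangent sheaf of
  singular varieties}, Algebr. Geom. \textbf{3} (2016), 508--542.

\bibitem{guenancia-taji} H.~Guenancia and B.~Taji, \emph{Orbifold stability and
  Miyaoka--Yau inequality for minimal pairs}, Geom. Topol. \textbf{26} (2022),
  1435--1482.

\bibitem{guerra-pirola} L.~Guerra and G.~P.~Pirola, \emph{On rational maps from a
  general surface in $\mathbb{P}^3$ to surfaces of general type},
  arXiv:math/0611026.

\bibitem{huybrechts-lehn} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli
  spaces of sheaves}, second edition, Cambridge Univ. Press, 2010.

\bibitem{kawamata} Y.~Kawamata, \emph{On deformations of compactifiable complex
  manifolds}, Math. Ann. \textbf{235} (1978), 247--265.

\bibitem{kazhdan} D.~Kazhdan, \emph{Some applications of the Weil
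  representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{kollar} J.~Koll\'ar, \emph{Singularities of pairs}, Algebraic geometry,
  Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 1, Amer. Math.
  Soc., 1997, 221--287.

\bibitem{langer} A.~Langer, \emph{Bogomolov's inequality for Higgs sheaves in
  positive characteristic}, Invent. Math. \textbf{199} (2015), 889--920.

\bibitem{lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I,
  II}, Springer, 2004.

\bibitem{miyaoka-chern} Y.~Miyaoka, \emph{On the Chern numbers of surfaces of
  general type}, Invent. Math. \textbf{42} (1977), 225--237.

\bibitem{miyaoka-minimal} Y.~Miyaoka, \emph{The Chern classes and Kodaira
  dimension of a minimal variety}, Algebraic geometry, Sendai 1985, Adv. Stud.
  Pure Math. \textbf{10}, 1987, 449--476.

\bibitem{mochizuki} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for
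  tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

\bibitem{reider} I.~Reider, \emph{Vector bundles of rank $2$ and linear systems
  on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem{simpson} C.~T.~Simpson, \emph{Constructing variations of Hodge structure
  using Yang--Mills theory and applications to uniformization}, J. Amer. Math.
  Soc. \textbf{1} (1988), 867--918.

\bibitem{stover-urzua} M.~Stover and G.~Urz\'ua, \emph{Rigid surfaces arbitrarily
  close to the Bogomolov--Miyaoka--Yau line}, arXiv:1909.00435.

\bibitem{sun} H.~M.~Sun, \emph{Tilt-stability, vanishing theorems and
  Bogomolov--Gieseker type inequalities}, arXiv:1609.03245.

\bibitem{yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in
  algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977),
  1798--1799.

\end{thebibliography}

\end{document}
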